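\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\s{\sigma}
\def\1{\mathbf 1}
\def\E{\mathbf E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\KL{\operatorname{KL}}
\def\Var{\operatorname{Var}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\ol}{\overline}

\begin{document}
\title{On the spectral gap for colorings of random regular graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vertices of $\G_q(H)$ are the proper $[q]$-colorings of the hypergraph $H$, and two colorings are adjacent if they differ at one vertex. Let $H$ be the random $d$-regular $k$-uniform hypergraph on $n$ vertices, $k\ge2$, and let $q$ be large. We prove that if
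$$d\le q^{k-1}\Big(\log q-\log\log q+\log\tfrac{k}{k-1}-\e\Big)$$
then w.h.p.\ $\G_q$ is connected and its spectral gap is bounded below independently of $n$. Thus Glauber Dynamics has relaxation time $O(n)$ and mixes in $O(n^2)$ steps from every coloring. The bound on $d$ is the first moment threshold for isolated vertices of $\G_q$. For graphs it allows $q=(1+o(1))d/\log d$, where earlier mixing results needed $q>d$.
\end{abstract}

\section{Introduction}
Let $H=H_{n,d;k}$ be chosen uniformly from the $d$-regular $k$-uniform hypergraphs on $V=[n]$. Here $k,d,q$ are fixed and $n\to\infty$ with $k\mid dn$. The case $k=2$ is the random regular graph. Let $\Omega_q$ be the set of maps $V\to[q]$ with no monochromatic edge, and join two of them in $\G_q$ when they differ at exactly one vertex. A step of {\em Glauber Dynamics} picks a random vertex and gives it a uniformly random color among those that keep the coloring proper. The chain is ergodic exactly when $\G_q$ is connected. We ask how large $d$ can be if it is to mix rapidly.

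{\bf Notation:} $C$ denotes constants that depend only on $k$ and $\e$, and $K$ denotes constants that may also depend on $q$. The symbols $O(\cdot)$, $o(\cdot)$ refer to $q\to\infty$, and $o_n(1)$ refers to $n\to\infty$. We put
$$Q=q^{k-1},\qquad \theta=d/Q,\qquad \ell=qe^{-\theta}.$$
One should think of $\ell$ as the number of colors available to a vertex in a typical coloring.

\begin{theorem}\label{th1}
Let $k\ge2$ and $0<\e\le1/2$. Suppose that $q$ is sufficiently large and that
\begin{equation}\label{hyp}
\ell\ge(1+\e)\frac{k-1}{k}\log q .
\end{equation}
Then w.h.p.\ the following hold for $H_{n,d;k}$.
\begin{enumerate}[(i)]
\item $\G_q$ is connected, and the second smallest eigenvalue of its combinatorial Laplacian is at least $\ell/C$.
\item Glauber Dynamics has relaxation time at most $Cqn/\ell$. From any initial coloring it is within total variation distance $\eta$ of uniform after $Kn(n+\log(1/\eta))$ steps.
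\end{enumerate}
\end{theorem}

Solved for $q$, condition \eqref{hyp} reads $q\ge(1+o(1))((k-1)d/\log d)^{1/(k-1)}$. Anastos and Frieze \cite{AF} proved that $\G_q$ is connected for the Erd\H{o}s--R\'enyi hypergraph of average degree $d$, under a condition with the same leading term. In our notation they need $\theta\le\log q-(5-\frac1{k-1}+o(1))\log\log q$. They pointed out that rapid mixing was known only for graphs with $q\ge(1.76\ldots)d$ \cite{EHSV}. Theorem \ref{th1} removes this gap in the regular model, for every $k$.

The bound of \cite{EHSV} for $G_{n,d/n}$ was recently lowered to $(1+\e)d$ by Li and Yang \cite{LY} and to $d+d^{1/2+\e}$ by Schiller \cite{S}. We know of no earlier result on mixing from every start for colorings of random graphs with $q<d$. Such results are known for colorings of trees \cite{SZ}, and there are analogues beyond uniqueness for the hard-core model on random regular graphs \cite{CCCYZ,GJMPPS}. Galanis and Zhang \cite{GZ} sample colorings of $G_{n,d/n}$ for $q\ge d/\log d$ by inserting edges one at a time, which gives no information about Glauber Dynamics. For simple hypergraphs, the analysis of Glauber Dynamics with $O(d^{1/(k-1)})$ colors in \cite{AF2} needs a random start and $q\ge C\log n$.

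The constant in \eqref{hyp} is the natural one. There are about $q^{(k-1)n/k}$ colorings in expectation, and in a given coloring each vertex is unable to move with probability about $e^{-\ell}$. So isolated vertices of $\G_q$ should appear as soon as $\ell<(1-\e)\frac{k-1}k\log q$. We do not prove this converse. In the Erd\H{o}s--R\'enyi model, Molloy \cite{M} and Ayre and Greenhill \cite{AG} showed that even typical colorings have vertices that can never be recolored once $\theta\ge\log q+\log\log q+O(1)$. Our proof uses regularity and does not cover that model.

Section \ref{thaw} defines a property that we call {\em thawing} and shows that it implies a spectral gap. Section \ref{rand} shows that $H_{n,d;k}$ has this property w.h.p.

Several of our tools come from earlier work. We use the Bochner method \cite{BCDP}, which was applied to random regular graphs in \cite{GJMPPS}. Lemma \ref{boch} is a weighted hypergraph form of an inequality of Haqi \cite{Ha}, see also \cite{S}. Lemma \ref{cell} follows the recursion of Martinelli, Sinclair and Weitz \cite{MSW}. Property (H4) is a form of the star--edge entropy inequality \cite{BS}. Belief Propagation was linked to Glauber Dynamics in \cite{EHSVY}, distributions of small energy were studied in \cite{LMRRW}, and high moments of tree marginals were used in \cite{GZ}.

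\section{Outline argument}
If $\cL$ is the Laplacian of a connected graph, then $\|\cL f\|^2\ge\lambda(f,\cL f)$ implies a gap of $\lambda$. The expansion of $\|\cL f\|^2$ has a diagonal term, which is large when vertices have many available colors, and a cross term from pairs of vertices that compete for a color. When $q<d$ neither can be controlled coloring by coloring, since a proper coloring can be frozen on a large ball. We therefore keep a third term, the energy of the gradient of $f$.

Thawing says that a function of small energy has almost no mass on colorings that impose a noticeable bias on the center of some large ball. Given this, we can average the gradient of $f$ over balls. The cross term then becomes a quadratic form in the adjacency matrix, whose least eigenvalue is $-O(\sqrt d)$.

To prove thawing we run Belief Propagation with a coloring as initial condition. By \eqref{hyp}, every coloring has a positive fraction of vertices with many available colors. Small energy prevents the color frequencies of the messages from oscillating. From these two facts we show that the messages converge to uniform, first in entropy and then exponentially fast in a high $L^m$ norm. The high norm lets us pass from most vertices to all vertices within radius $\frac1{1000k}\log_qn$.

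Throughout, we allow vertices to be blank with a tiny weight $t$. This makes the chain irreducible. Our bound on the gap does not depend on $t$, and letting $t\to0$ proves connectivity as well.

\section{Thawing}\label{thaw}
Until the final proof we assume \eqref{hyp} and $d\ge q/(4k)$. Note that $\theta\le\log q$. Put
$$R=\Big\lfloor\frac{\log_qn}{1000k}\Big\rfloor,\qquad \ell_0=\delta\ell,$$
where $\delta=\delta(k,\e)$ is the small constant chosen in Lemma \ref{soft}. Let $A_{uv}$ be the number of edges containing the distinct vertices $u,v$, and let $A_{uu}=0$. The {\em $j$-ball} of $u$ consists of the edges that contain a vertex within distance $j$ of $u$. Cycles are those of the incidence graph. In this section $H$ is any $d$-regular $k$-uniform hypergraph, with $n$ large, such that:
\begin{enumerate}
\item[(H1)] $A=\frac{(k-1)d}{n}\1\1^T+A'$, where $\|A'\|\le C\sqrt d$.
\item[(H2)] No $(R+4)$-ball contains two cycles. For $j\le R+4$, at most $(kd)^{2j}\log^2n$ of the $j$-balls contain a cycle.
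\end{enumerate}

\paragraph{Configurations.} A {\em configuration} is a map $\s:V\to[q]\cup\{0\}$ in which no edge has all its vertices of one color $c\in[q]$. The value $0$ is the blank, and is not called a color. Put $t_0=t$ and $t_c=1$, and let $\mu(\s)\propto\prod_ut_{\s_u}$. We take $t>0$ as small as we like {\em after} fixing $H$, and absorb errors that vanish with $t$. Norms and inner products of functions of $\s$ are those of $L^2(\mu)$.

An edge $e\ni u$ {\em blocks} $c$ at $u$ if all of $e-u$ has color $c$. Let $L_u$ be the set of unblocked colors, and $L_{u\to e}$ the same set when $e$ is ignored. A {\em move} changes $\s_u$ to some $a\in L_u\cup\{0\}$. Let $\nabla_{u,a}h$ be the resulting change in $h$, or $0$ if $a$ is blocked. Put
$$\cL h=-\sum_{u,a}t_a\nabla_{u,a}h,\qquad \cE(h)=(h,\cL h)=\tfrac12\sum_{u,a}t_a\|\nabla_{u,a}h\|^2 .$$
For a probability measure $\nu$ with the same weights on a set of configurations, $\cE_\nu$ counts only the moves within that set. The {\em gap} of $\nu$ is $\min\cE_\nu(h)/\Var_\nu(h)$.

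We use three simple facts. First, the gap of a product measure is the least gap of a factor. Second, if at most $s$ moves leave a set $Y$ from any point of $Y$, then extending a function $h$ on $Y$ by zero adds at most $s\|h\|^2$ to its energy. So conditioning on $Y$ lowers the gap by at most $s$. Third, for any event $Y$,
\begin{equation}\label{event}
\nu(Y)\,\nu(h^2)\le2\nu(\1_Yh^2)+3\Var_\nu(h).
\end{equation}

\paragraph{Messages.} Given $\s$, we define vectors $\pi^r_{u\to e}\in[0,1]^q$, where $e$ is an edge containing $u$ or the symbol $*$. We call $r$ the {\em level}. Let $\1_{\s_u}$ be the indicator vector of the color $\s_u$, or the zero vector if $u$ is blank. Put $\pi^0_{u\to e}=\1_{\s_u}$ and
$$X^r_{e\to v}(c)=\prod_{u\in e-v}\pi^r_{u\to e}(c),\qquad
p^{r+1}_{v\to e}(c)=\prod_{e'\ni v,\,e'\ne e}\big(1-X^r_{e'\to v}(c)\big),\qquad Z^{r+1}_{v\to e}=\sum_cp^{r+1}_{v\to e}(c).$$
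If $Z^{r+1}_{v\to e}\ge\ell_0$ then $\pi^{r+1}_{v\to e}=p^{r+1}_{v\to e}/Z^{r+1}_{v\to e}$, and this message is {\em soft}. Otherwise $\pi^{r+1}_{v\to e}=\1_{\s_v}$, and it is {\em pinned}. Level $0$ messages are pinned. We omit ``$\to*$'', and call $v$ soft or pinned according as $\pi_v$ is. We write $x=q\pi$ and $\xi=QX$, so that uniform messages have $x=\xi=1$.

Let $\cG$ be the set of $\s$ such that $\|x^r_{u\to e}-1\|_\infty\le1/q$ for all edges $e$, all $u\in e$ and all $R/2\le r\le R$.

\begin{definition}
$H$ is {\em $\alpha$-thawing} if for all sufficiently small $t$ and all $h$,
$$\|\1_{\cG^c}h\|^2\le\alpha\big(\|h\|^2+\cE(h)\big).$$
\end{definition}

\begin{theorem}\label{det}
If $H$ satisfies (H1), (H2) and is $\alpha$-thawing, with $\alpha$ sufficiently small in terms of $k,\e,q$, then $\mu$ has gap at least $\ell/C$ for all sufficiently small $t$.
\end{theorem}

Suppose that the $r$-ball of $u$ has no cycle. The recursion for $\pi^r_{u\to e}$ then runs on a tree $\cT_r(u,e)$ of height $r$. A vertex of this tree is {\em free} if it and all its ancestors send soft messages. The {\em cell} of $\s$ consists of the configurations of $H-e$ that agree with $\s$ off the free vertices. The messages in the tree do not depend on the values of the free vertices. So they are constant on each cell, and the cells form a partition. The {\em cell measure} has weights $\prod t_{\s_v}$. By the usual recursion for marginals on a tree, its marginal at the root tends to $\pi^r_{u\to e}$ as $t\to0$.

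\begin{lemma}\label{cell}
Every cell measure has gap at least $\ell/C$. This remains true if one color is forbidden at the root, or if the root is declared soft whenever $Z\ge\ell_0-1$.
\end{lemma}
\begin{proof}
First consider a free vertex $v$, with the cell measure of its subtree and at most one color forbidden at $v$. Under $\Pr_0$, draw the children of $v$ independently from their own cell measures. Let $L$ be the set of colors that are neither blocked nor forbidden at $v$, and let $p(c)=\Pr_0(c\in L)$. Then $\sum_cp(c)\ge\ell_0/2$. The joint law of $\s_v=a$ and the children is $t_a\1[a\in L\cup\{0\}]/Z$ times $\Pr_0$, where $Z=t+\sum_cp(c)$.

Each edge blocks at most one color. So the events $c\in L$ are negatively associated, also after conditioning on $a\in L$. An edge either blocks some color surely or blocks each color with probability at most $2/\ell_0$. Hence, by convexity and \eqref{hyp},
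$$\E(|L|\mid\s_v=a)\ge\sum_cp(c)^{1+C/\ell}\ge q(\ell_0/2q)^{1+C/\ell}\ge2\ell_1$$
for some $\ell_1\ge\ell/C$. Let $\chi=\1[|L|\ge\ell_1]$. Chebyshev's inequality gives $\Pr(\chi=0\mid\s_v=a)\le C/\ell$.

Let $P$ be conditional expectation given the children. Then $\Pi=\chi(1-P)$ is an orthogonal projection. For a centered function $\varphi$ of $\s_v$,
$$\|\chi P\varphi\|^2\le\frac{1}{Z\ell_1}\Var_0\Big(\sum_{c\in L}\varphi(c)\Big)\le\frac2{Z\ell_1}\sum_cp(c)\varphi(c)^2\le\frac2{\ell_1}\|\varphi\|^2,$$
where we applied negative correlation to the positive and negative parts of $\varphi$. Thus $\|\varphi-\Pi\varphi\|^2\le C\|\varphi\|^2/\ell$. Now let $g$ be a centered function of $v$ and its children, and let $\varphi=\E(g\mid\s_v)$. We have $\|\varphi\|^2=(\varphi,\Pi g)+(\varphi-\Pi\varphi,g)$. Also $\|\Pi g\|^2\le\cE_v(g)/\ell_1$, where $\cE_v$ counts the moves at $v$. Therefore
\begin{equation}\label{one}
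\|\varphi\|^2\le\frac C\ell\big(\cE_v(g)+\|g-\varphi\|^2\big).
\end{equation}

Given $h$ on the cell, let $h_j$ be its conditional expectation given the values at depths at most $j$. Let $h_{-1}$ be its mean and $V_j=\|h_j-h_{j-1}\|^2$. Given the depths below $j$, the edges leading to depth $j$ are independent. Within one such edge the free vertices have a product law, possibly conditioned on not all taking one color. The second fact above, applied to the chain that resamples each of them at rate one, shows that the Efron--Stein inequality holds with a factor $2$.

Apply \eqref{one} to each free $v$ at depth $j$, conditionally on the other values at depths at most $j$. We take for $g$ the conditional expectation $g_v$ of $h$ given these values, $v$ and its children. Jensen's inequality gives $\cE_v(g_v)\le\cE_v(h)$. Conditional independence of the subtrees gives $\sum_v\|g_v-h_j\|^2\le V_{j+1}$. So $V_j\le\frac C\ell(\sum_v\cE_v(h)+V_{j+1})$. Now sum over $j$.
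\end{proof}

Fix a function $f$, and write $f_{u,c}=\nabla_{u,c}f$ for $c\in[q]$. Let $\cD_{u,c}$ be the part of $\cE(f_{u,c})$ due to moves at vertices other than $u$ that stay within $\{c\in L_u\}$. Put
$$S=\sum_{u,c}\|f_{u,c}\|^2\ge\cE(f),\qquad\cD=\sum_{u,c}\cD_{u,c}.$$
Let $\1_{uvc}$ indicate that some edge containing $u,v$ has all its other vertices colored $c$.

\begin{lemma}\label{boch}
$\displaystyle\|\cL f\|^2\ge\frac12\sum_{u,c}\mu(|L_u|f_{u,c}^2)+\frac12\cD+\sum_c\sum_{u\ne v}\mu(\1_{uvc}f_{u,c}f_{v,c})$.
\end{lemma}
\begin{proof}
Write $\cL=\sum_u\cL_u$. We have $\cL_u=(|L_u|+t)(1-P_u)$, where $P_u$ averages over $\s_u$. So $\sum_u\|\cL_uf\|^2$ is at least the first term. For $u\ne v$,
$$(\cL_uf,\cL_vf)=\sum_{a,b}t_at_b\,\mu(\nabla_{u,a}f\,\nabla_{v,b}f).$$
If the two moves can be made together they span a square of configurations. The weight $\mu(\s)t_at_b$ is the same at its four corners, and the four products add up to $(\nabla_{u,a}\nabla_{v,b}f)^2$. These terms contribute at least $\cD/2$. Two legal moves cannot be made together exactly when $a=b=c\in[q]$ and $\1_{uvc}=1$.
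\end{proof}

Since $\cE(f_{u,c})\le\cD_{u,c}+K\|f_{u,c}\|^2$, thawing gives
\begin{equation}\label{bad}
\sum_{u,c}\|\1_{\cG^c}f_{u,c}\|^2\le K\alpha(\cD+S).
\end{equation}

Call $u$ {\em ordinary} if its $(R+3)$-ball has no cycle, and then put $H_u=H$. Otherwise let $H_u=H-e_u$, where $e_u$ is an edge of the cycle. We study $f_{u,c}$ on the configurations of $H_u$ or $H_u-e$, keeping the weights $\mu$ and extending $f_{u,c}$ by zero. Trees and cells near $u$ are taken in $H_u$. An edge is {\em cyclic} if it lies on a cycle in the $(R+3)$-ball of one of its vertices. By (H2), each vertex is in at most two cyclic edges.

A cell of height $R-1$ or $R$ is {\em flat} if all its messages at level $R-3$ satisfy $\|x-1\|_\infty\le q^{-1/2}$. At the higher levels all messages are then soft, with $x=1+O(q^{-1/3})$ and $p=(1+O(q^{-1/3}))\ell/q$.

If $\s\in\cG$ then its cells are flat. Indeed, at a tree vertex of level above $R/2+1$, all but at most $k$ incoming edge messages are the same in $H_u$ as in $H$. As $\sum_cX(c)\le1$ for every edge, the outgoing message is soft with $x\le2$. One level higher we then get $x=1+O(q^{-1}\log q)$.

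Fix a non-cyclic edge $e\ni u$. For $v\in e$ let $\cA_{v,c}=\{\s_v\ne c,\ c\in L_{v\to e}\}$. By negative correlation, this event has probability at most $2\ell/q$ in a flat cell rooted at $(v,e)$. The next lemma improves Lemma \ref{cell} on this event by a factor $1+\theta$, which we need when $\ell$ has order $\log q$.

\begin{lemma}\label{hardy}
Let $\nu$ be a product of flat cell measures, one rooted at $(w,e)$ for each $w\in e-u$. If $\nu(g)=0$ and $v\in e-u$, then
$$\nu(\1_{\cA_{v,c}}g^2)\le\frac{C}{(1+\theta)\ell}\,\cE_\nu(g).$$
\end{lemma}
\begin{proof}
By Lemma \ref{cell}, $\ell\nu(g^2)\le C\cE_\nu(g)$. Write $\cA=\cA_{v,c}$. Given $\cA$ and $\s_v=a$, the branches below the child edges $e'$ of $v$ are independent. Each is a product of cell measures, conditioned on $e'$ blocking neither $a$ nor $c$, and so has gap at least $\ell/C$.

Fix a vertex $z\in e'-v$ for each $e'$. Let $Y_{e'}$ be the event that $e'-v-z$ has color $c$, that $\s_z\notin\{a,c\}$, that $c\in L_{z\to e'}$ and that $|L_{z\to e'}|\le2\ell$. By flatness and Chebyshev's inequality, its conditional probability is at least $\ell/(2Q)$. Apply \eqref{event} in each branch and add the results:
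$$\tfrac13\theta\ell\,\nu(\1_\cA g^2)\le2\sum_{e'}\nu(\1_{\cA\cap Y_{e'}}g^2)+C\cE_\nu(g)/\ell .$$
For $\s\in\cA\cap Y_{e'}$, giving $z$ the color $c$ is a move. In the resulting $\s'$, the edge $e'$ is the only child edge blocking $c$ at $v$. So $\s'$ determines $e'$, and its preimages have total weight at most $(2\ell+1)\nu(\s')$. Using $g(\s)^2\le2(g(\s)-g(\s'))^2+2g(\s')^2$, we see that the sum is at most $2\cE_\nu(g)+C\ell\nu(g^2)\le C\cE_\nu(g)$.
\end{proof}

For $w\in e$, let $\Pi_w$ average over the cell of $\cT_R(w,e)$ if that cell is flat, and give $0$ otherwise. These are commuting orthogonal projections. Put $\Pi_{-u}=\prod_{w\in e-u}\Pi_w$ and $\Pi_e=\Pi_u\Pi_{-u}$. Define $\Pi'_{-u}$ in the same way with height $R-1$. For $v\in e-u$, let $\cB_{v,c}$ be the event that $\cA_{v,c}$ holds and $e-u-v$ has color $c$.

\begin{lemma}\label{proj}
There are numbers $\cD_{u,c,e}\ge0$, with total at most $C(\cD+S)$, such that $h=f_{u,c}$ satisfies
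\begin{align}
\|h-\Pi_{-u}h\|^2+\|h-\Pi'_{-u}h\|^2&\le\frac C\ell\cD_{u,c,e}+\frac CQ\|h\|^2,\label{pa}\\
\|\1_{\cB_{v,c}}(h-\Pi_{-u}h)\|^2&\le\frac{C}{(1+\theta)\ell}\cD_{u,c,e}+\frac{C\ell}{Q^2}\|h\|^2.\label{pb}
\end{align}
\end{lemma}
\begin{proof}
Let $Y$ be the event that $e$ blocks neither $c$ nor $\s_u$ at $u$. Then $h$ vanishes off $Y$. Let $\cD_{u,c,e}$ be the energy of $h$ due to moves within $Y$ at vertices of the trees $\cT_R(w,e)$, $w\in e-u$, plus $q^2\|\1_{\cG^c}h\|^2$. These trees are disjoint as $e$ varies, and deleting $e_u$ adds at most $2k\|h\|^2$ to the energy. With \eqref{bad}, this bounds the total.

Cells that are not flat contribute at most $\|\1_{\cG^c}h\|^2$ to each norm. Consider a product $\nu$ of flat cells. We may assume $\s_u\ne c$, as otherwise $h=0$. Let $b=\nu(h\mid Y)$ and $g=(h-b)\1_Y$. A move that leaves $Y$ starts in some $\cA_{w,a}$ with $a\in\{c,\s_u\}$, and gives $w$ the color $a$. By Lemma \ref{hardy}, such moves account for at most half of $\cE_\nu(g)$. So $\cE_\nu(g)$ is at most twice the energy of $h$ within $Y$.

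Now $h-\nu(h)=g+b(\1_Y-\nu(Y))$, and $b^2\le2\nu(h^2)$. Lemmas \ref{cell} and \ref{hardy} deal with $g$. For the other term we use $\nu(Y^c)\le C/Q$ and $\nu(\cB_{v,c}\setminus Y)\le C\ell/Q^2$. The last event is empty if $k\ge3$, and is $\{\s_v=\s_u,\ c\in L_{v\to e}\}$ if $k=2$ and $u$ is not blank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Take a flat cell of $\cT_R(u,*)$, and condition on $\s_u$ and on $c\in L_u$. As in Lemma \ref{hardy}, the branches are independent and have gap at least $\ell/C$. Also $|L_u|\ge\ell/2+1$ with probability $1-o(1)$. Restoring $e_u$ removes at most one color. So \eqref{event} and \eqref{bad} give
$$\ell S\le C\Big(\sum_{u,c}\mu(|L_u|f_{u,c}^2)+\cD+S\Big).$$
Thus the first two terms in Lemma \ref{boch} add up to at least $(\ell S+\cD)/C$. Call a quantity {\em negligible} if it is $o(\ell S+\cD)$. We show that the third term is bounded below by a negligible quantity.

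Pairs $u,v$ in a cyclic edge contribute $O(S)$. Any other contributing pair lies in a unique edge $e$. Its term is $(\1_Ff_{u,c},\1_Ff_{v,c})$, where $F=\cA_{u,c}\cap\cB_{v,c}$ is symmetric in $u$ and $v$. We have
$$\|\1_F\Pi_{-u}f_{u,c}\|^2\le\frac{C\ell}Q\|f_{u,c}\|^2,$$
and these bounds sum to $O(\theta\ell S)$. By \eqref{pb} and Cauchy--Schwarz, the total cost of replacing each $f_{u,c}$ by $\Pi_{-u}f_{u,c}$ is at most
$$C\Big(\sqrt{(\cD+S)S}+\frac{\theta\ell S}{\sqrt Q}+\frac{\cD+S}\ell\Big),$$
which is negligible.

If $u$ or $v$ is not ordinary, we bound the term by the product of the two norms before making this replacement. This leaves $C\ell Q^{-1}\|f_{u,c}\|\|f_{v,c}\|$. Only a fraction $o_n(1)$ of the vertices are not ordinary. So by (H1) these terms sum to $O(\ell\sqrt dS/Q)$, which is negligible.

Now let $u,v$ be ordinary. The cells of the $k$ vertices of $e$ are independent, and so
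$$(\1_F\Pi_{-u}f_{u,c},\Pi_{-v}f_{v,c})=\mu\Big(\Pi_ef_{u,c}\cdot\Pi_ef_{v,c}\cdot\prod_{w\in e-u-v}\Pi_w\1[\s_w=c]\Big).$$
Where the first two factors are nonzero, the last product is $(1+O(q^{-1/3}))q^{2-k}$. If $g$ is supported on $\cA_{u,c}$ then $\|\Pi_ug\|^2\le\frac{2\ell}q\|g\|^2$. So replacing the product by $q^{2-k}$ costs $O(q^{-1/3}\theta\ell S)$ in total.

Let $y_{u,c}$ be the average of $f_{u,c}$ over the cell of $\cT_R(u,*)$ if $u$ is ordinary and this cell is flat, and let it be $0$ otherwise. This function does not depend on $e$. For ordinary $u$ it equals $(1+O(1/Q))\Pi_u\Pi'_{-u}f_{u,c}$, except that it vanishes when $e$ is monochromatic, which has conditional probability $O(1/Q)$. Hence $\|y_{u,c}\|^2\le\frac{C\ell}q\|f_{u,c}\|^2$, and by \eqref{pa},
$$\|y_{u,c}-\Pi_ef_{u,c}\|^2\le\frac{C\ell}q\Big(\frac{\cD_{u,c,e}}\ell+\frac{\|f_{u,c}\|^2}Q\Big).$$
Replacing each $\Pi_ef_{u,c}$ by $y_{u,c}$ therefore costs at most $\frac{C\ell}Q\sqrt{dS}\sqrt{(\cD+S)/\ell+\theta S}$. This is negligible. What remains is
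$$q^{2-k}\sum_c\mu\Big(\sum_{u,v}A_{uv}y_{u,c}y_{v,c}\Big)\ge-Cq^{2-k}\sqrt d\sum_{u,c}\|y_{u,c}\|^2\ge-\frac{C\sqrt d}Q\,\ell S,$$
by (H1), and the last quantity is negligible too.

So $\|\cL f\|^2\ge\ell\,\cE(f)/C$, and every nonzero eigenvalue of $\cL$ is at least $\ell/C$. The eigenvalue $0$ is simple, because every configuration is connected to the all-blank one.
\end{proof}

\section{Random Hypergraphs}\label{rand}
It remains to prove the following.
\begin{lemma}\label{main}
W.h.p.\ $H_{n,d;k}$ satisfies (H1), (H2) and is $o_n(1)$-thawing.
\end{lemma}

We fix a large constant $m=m(k)$ and then a much larger constant $M=M(k,m)$. A bar denotes an average over vertices, and $\av{\cdot}$ denotes an average over colors. Let $\phi(x)=x\log x-x+1$, and let $\KL$ denote relative entropy. Note that $(x-1)^2\le2\max(x,1)\phi(x)$.

\subsection{Properties of $H_{n,d;k}$}
Suppose that the vertices receive independent labels from a fixed finite alphabet, with laws $\nu_u$. Let $I=\ol{\KL(\nu_u\|\bar\nu)}$. This is at most $\ol{\KL(\nu_u\|\nu')}$ for any law $\nu'$. Let $P$ be the law of the labels on the star of edges at a random vertex, and $P_e$ the law of the labels on a random edge, both randomly ordered. Under $P^\circ$ the center has law $\bar\nu$, and given its label the $d$ edges are drawn independently from the conditional law under $P_e$. Under $\E_0$ all labels in the star are independent with law $\bar\nu$.

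\begin{lemma}\label{props}
W.h.p.\ $H_{n,d;k}$ satisfies (H1), (H2) and the following, where $C_1=C_1(k)$.
\begin{enumerate}
\item[(H3)] If $U\subseteq V$ and $|U|\le nq^{-C_1}$, then at most $2|U|$ edges have two or more vertices in $U$, and at most $2|U|$ vertices outside $U$ lie in two or more edges that meet $U$.
\item[(H4)] For any given alphabet, uniformly over all choices of $(\nu_u)$,
$$\KL(P\|P^\circ)+\tfrac dk\KL(P_e\|\bar\nu^{\otimes k})\le I+o_n(1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
W.h.p.\ every nontrivial eigenvalue of $A$ lies within $2\sqrt{(k-1)(d-1)}+o_n(1)$ of $k-2$. This is due to Friedman \cite{F} for $k=2$ and to Dumitriu and Zhu \cite{DZ} for $d\ge k\ge3$, and it gives (H1). For the rest we use the configuration model, which is simple with probability bounded away from zero.

A $j$-ball contains a cycle with probability at most $K(kd)^{2j}/n$, and two cycles with probability at most $K(kd)^{4j}/n^2$. This gives (H2).

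The expected number of sets of $j$ edges that cover at most $(k-1.1)j$ vertices is at most $(Cd)^j(j/n)^{j/10}$. So w.h.p.\ there is none with $j\le n/(Cd)^{11}$. Now $j$ edges with two vertices in $U$ cover at most $|U|+(k-2)j$ vertices, and so $j\le|U|/0.9$. If $s$ vertices outside $U$ each lie in two edges meeting $U$, then these $j\le2s$ edges cover at most $|U|+(k-1)j-s$ vertices, and so $s\le|U|/0.8$. This gives (H3).

Let $\mathsf H$ denote entropy. Up to polynomial factors, there are $e^{n\mathsf H(\bar\nu)}$ labelings with frequencies $\bar\nu$. Each has empirical edge law $P_e$ with probability $e^{-(dn/k)\KL(P_e\|\bar\nu^{\otimes k})}$. Given this, the edge types are distributed uniformly at random among the half-edges of each label. So the empirical star law is $P$ with probability $e^{-n\KL(P\|P^\circ)}$. There are polynomially many empirical laws. By Markov's inequality, w.h.p.\ none of them is attained more than $e^{\sqrt n}$ times its expected number.

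On the other hand, for any $(\nu_u)$, Chebyshev's inequality gives at least $\exp\{n(\mathsf H(\bar\nu)-I-o_n(1))\}$ labelings whose empirical star law is $P+o_n(1)$. The exponent of the expected number is $n(\mathsf H(P)-\frac{(k-1)d}k\mathsf H(P_e))$, which is continuous in $P$. Comparing the two counts gives (H4).
\end{proof}

From now on $H$ is fixed, satisfies (H1)--(H4) for the finitely many alphabets used below, and $n$ is large. We omit $o_n(1)$ terms where they do not matter. The relative entropy of $P$ with respect to independent labels is $\KL(P\|P^\circ)+d\KL(P_e\|\bar\nu^{\otimes k})\le kI$. So for any function $F$ of a labeled star,
\begin{equation}\label{DV}
\E_PF\le kI+\log\E_0e^F .
\end{equation}
Let $\rho_c$ be the frequency of the color $c$ in a configuration. Applying (H4) to the indicator of this color class gives $\frac dk\rho_c^k\le\rho_c\log(e/\rho_c)$. Hence
\begin{equation}\label{class}
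\theta(q\rho_c)^j\le C\log q\qquad(0\le j\le k-1).
\end{equation}

For $j\le k$, let $T(f_1,\dots,f_j)$ be the mean of $\prod_if_i(v_i)$ over a random ordered edge $(v_1,\dots,v_k)$.

\begin{lemma}\label{mix}
\begin{enumerate}[(i)]
\item If $f_i:V\to[0,b]$, $b\ge2$ and $0<\eta\le1$, then
$$\Big|T-\prod_i\bar f_i\Big|\le\eta\prod_i\bar f_i+\frac{Cb^{j-1}}{\eta d}\sum_i\min\Big\{\ol{\phi(f_i)},\ \bar f_i\log q+bq^{-M-1}\Big\}+o_n(1).$$
\item If $f_i:V\to[0,1]$, then $|T-\prod_i\bar f_i|\le Cd^{-1/6}\sum_i\Var(f_i)+o_n(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Label $u$ by independent bits with means $f_i(u)/b$. Comparing the $i$th bit with a bit of mean $1/b$ or $q^{-M-1}$ shows that $I$ is at most $C/b$ times the displayed sum. Use (H4) and the variational formula for $\KL(P_e\|\bar\nu^{\otimes k})$, with $\pm\eta$ times the product over $i$ of the $i$th bit of $v_i$ as test function. Since $e^{\pm\eta}-1\le\pm\eta+\eta^2$, the claim follows.

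(ii) Let $s=\sum_i\Var(f_i)$. Part (i) gives the bound $Cd^{-1/2}$, so we may assume $s\le d^{-1/3}$. Expand $T$ in the functions $z_i=f_i-\bar f_i$. The linear terms vanish, and the quadratic terms are $O(d^{-1/2}s)$ by (H1). For the others use $|z_1z_2z_3|\le\sum_{i<i'}|z_iz_{i'}|^{3/2}$. By (H1), $T(|z_i|^{3/2},|z_{i'}|^{3/2})\le s^{3/2}+Cd^{-1/2}s$.
\end{proof}

For $1\le r\le R$, $c\in[q]$ and $z\in\{\ell_0-1,\ell_0\}$, put
$$\Delta_{r,c,z}=\frac1n\sum_u\1[Z_u^r\ge z]\Big(\frac{p^r_u(c)}{Z^r_u}-\1[\s_u=c]\Big).$$
Let $\Delta=\max|\Delta_{r,c,z}|$, and call $\s$ {\em balanced} if $\Delta\le n^{-1/10}$.

\begin{lemma}\label{bal}
If $\|h\|^2+\cE(h)\le1$, then $\mu(\1[\Delta\ge n^{-1/10}/2]\,h^2)\le n^{-1/10}$.
\end{lemma}
\begin{proof}
Fix $r,c,z$, and let $\kappa_u$ be the summand of $u$. For ordinary $u$, let $P_u$ average over the cells of $\cT_r(u,*)$, with threshold $z$ at the root. Then $P_u\kappa_u\to0$ as $t\to0$. If $v$ is at distance more than $2R+2$ from $u$, then $\kappa_v$ is constant on these cells. Replacing $h^2$ by $(P_uh)^2$ shows that $|\mu(\kappa_u\kappa_vh^2)|\le2\|h-P_uh\|$. The remaining pairs $u,v$ number at most $n^{1.01}$. By Lemma \ref{cell}, $\sum_u\|h-P_uh\|^2\le K(kd)^R\le n^{0.01}$. So $\mu(\Delta_{r,c,z}^2h^2)\le n^{-0.4}$. Now use Markov's inequality and a union bound.
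\end{proof}

\subsection{Most vertices become soft}
In this subsection and the next, $\s$ is an arbitrary balanced configuration. Let $\beta_r$ be the fraction of pinned vertices at level $r$, and put
$$\Phi_r(c)=\ol{\phi(x^r_u(c))}+\beta_r\log q+q^{-M},\qquad\Phi_r=\av{\Phi_r(c)}\le3\log q .$$

We need to compare the directed messages at level $r$ with functions of the vertex alone. Put
$$\tilde\pi_u=\1[Z_u\ge\ell_0-1]\,p_u/Z_u,\qquad\zeta_u=\max(\pi_u,\tilde\pi_u).$$
Balance gives $\bar\pi=\rho$ and $\bar\zeta\le2\rho$. Also $\sum_c\bar\zeta(c)\le1+\beta_r$.

Write $X^-=X^{r-1}_{e\to u}$. Each entry of $X^-$ is either $1$ or at most $1/\ell_0$. If $X^-(c)=1$ we call $e$ {\em hard} for $u$. In that case all of $e-u$ has color $c$ and is pinned at level $r-1$. Since $Z_u\le Z_{u\to e}\le Z_u+1$, we have
\begin{equation}\label{cav}
\begin{aligned}
\pi_{u\to e}(c)&\le\zeta_u(c)+2X^-(c)\tilde\pi_u(c)&&\text{if }X^-(c)<1,\\
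\pi_{u\to e}(c)&\ge(1-1/\ell_0)\pi_u(c)&&\text{if $u$ is soft.}
\end{aligned}
\end{equation}
Furthermore,
\begin{equation}\label{log}
\sum_{e\ni u}X^-(c)\le\log(1/p_u(c))\le\log(1/\tilde\pi_u(c)).
\end{equation}

In the next lemma $\zeta$ may also be replaced throughout by $\pi$. Define
$$\theta_c=d\bar\zeta(c)^{k-1},\qquad\theta_c^*=d\Big(\ol{\1[\zeta_u(c)=1]}\Big)^{k-1},\qquad\lambda_c=\min\Big\{e^{-\theta_c},\frac{\ell\log^2q}q\Big\},$$
$$\chi_v=\sum_{e\ni v}\ \sum_{u\in e-v}\ \sum_{c\ne\s_v}(\pi_{u\to e}(c)-\zeta_u(c))_+ .$$
By \eqref{class}, $\theta_c\le C\log q$. Call $c$ {\em $\eta$-open} if $\theta_c^*\le(1-7\eta)\log q$.

\begin{lemma}\label{Z}
Let $\eta,\kappa>0$ be constants with $\delta\le\kappa/30$, and let $1\le r<R$. If the $\eta$-open colors have $\sum\lambda_c\ge\kappa\ell$, then
$$\beta_{r+1}\le q^{-\eta/2}\Big(\Phi_r+\ol{(\chi_v-q^{\eta/2})_+}\Big).$$
\end{lemma}
\begin{proof}
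At most one entry of $\zeta_u$ equals $1$, and the other entries form a sub-probability vector. Label $u$ by the color of the former, if there is one, and by two independent samples $c_1,c_2$ from the latter. A sample may be empty. Let $\hat\zeta_u$ be the entry $1$, if present, plus $\frac12(\1_{c_1}+\1_{c_2})$, so that $\E\hat\zeta_u=\zeta_u$. Compare these labels with a reference label whose coordinates are empty, uniform and uniform, each apart from an exceptional probability $q^{-M}$. This gives $I\le C\Phi_r$.

Let $\hat X,\hat p$ be computed from the $\hat\zeta_u$ in the star of $v$. Put $b=\min(1,\ell q^{-\eta})$ and $\hat Z=\sum_c\min(\hat p(c),b)$. We first study $\hat Z$ under $\E_0$, where $\E_0\hat p(c)=(1-o(1))e^{-\theta_c}$.

We claim that $\E_0\min(\hat p(c),b)\ge\lambda_c/2$ for open $c$. If $b=1$ or $\theta_c\le(1-3.5\eta)\log q$, this follows from $\min(\hat p,b)\ge b\hat p$. Otherwise note that $d\Pr_0(\hat X(c)=1)\le\theta_c^*+o(\log q)$, and that $\hat X(c)\le1/2$ whenever $\hat X(c)<1$. Weight the law by $\hat p(c)$. The edges stay independent, and $\sum_e\hat X_e(c)$ now has mean at least $d\,\E_0(\hat X(1-\hat X))\ge1.5\eta\log q$. So $\hat p(c)\le q^{-\eta}\le b$ with weighted probability $1-o(1)$. This proves the claim, and so $\E_0\hat Z\ge\kappa\ell/2$.

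Let $\hat Z^{e}$ be the value of $\hat Z$ without the edge $e$. Then $0\le\hat Z^e-\hat Z\le2b$. Given the other edges, this difference has mean at most $C\hat Z^e\log q/d$. By Efron--Stein, $\Var_0\hat Z\le Cb\log q\,\E_0\hat Z=o((\E_0\hat Z)^2)$. So $\min(\hat Z,\kappa\ell/4)$ has mean at least $\kappa\ell/5$. This truncated variable does not depend on $e$ when $\hat Z^e>\kappa\ell/4+2$. Its edge exposure martingale therefore has increments at most $2b$ and total conditional variance at most $Cb\ell\log q$. Bernstein's inequality gives
$$\Pr{}_0(\hat Z\le\kappa\ell/10)\le\exp(-q^{2\eta/3}).$$
By \eqref{DV} with $F=q^{0.6\eta}\1[\hat Z\le\kappa\ell/10]$, we get $P(\hat Z\le\kappa\ell/10)\le Cq^{-0.6\eta}\Phi_r$.

Let $p^\zeta_v$ be computed from the $\zeta_u$, and put $Z^\zeta_v=\sum_c\min(p^\zeta_v(c),b)$. For ordinary $v$, multilinearity gives $\E\hat p=p_v^\zeta$, and so $\E\hat Z\le Z_v^\zeta$. By Markov's inequality, the fraction of $v$ with $Z_v^\zeta<\kappa\ell/20$ is at most $Cq^{-0.6\eta}\Phi_r$.

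Finally, $X^\zeta=\prod_u\zeta_u(c)$ is either $1$ or at most $1/2$. So $1-X\ge(1-X^\zeta)\big(1-2\sum_u(\pi_{u\to e}(c)-\zeta_u(c))_+\big)$. Hence $Z_v^{r+1}\ge Z_v^\zeta-b-2b\chi_v$. This is at least $\ell_0$ if $Z_v^\zeta\ge\kappa\ell/20$ and $\chi_v\le q^{0.9\eta}$.
\end{proof}

The exact constant in \eqref{hyp} is used only in the next proof.

\begin{lemma}\label{soft}
If $\delta$ is sufficiently small, then $\beta_r\le q^{-1/C}$ for $2\le r\le R$. For $2\le r<R$, Lemma \ref{Z} applies to $\zeta$ with $\eta=1/14$.
\end{lemma}
\begin{proof}
The constants $\kappa,\eta$ found below do not depend on $\delta$. If $\theta\ge\theta_0(k)$, then for all $y\ge0$,
$$\min\{e^{\theta(1-y^{k-1})},\log^2q\}\ge1+(k-1)\theta(1-y).$$
Indeed, the line is tangent to the exponential at $y=1$, where the exponential is convex, and it lies below the exponential at both ends of the interval of concavity. So $\sum_c\lambda_c\ge\ell\big(1-k\theta(\sum_c\bar\zeta(c)-1)_+\big)$. If $\theta<\theta_0$, then $\sum_c\lambda_c\ge\ell/C$, since half of the colors have $\bar\zeta(c)\le4/q$.

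Suppose that $\beta_r\le q^{-1/C}$. At most $2q\beta_r$ colors fail to be $\frac1{14}$-open, so Lemma \ref{Z} applies. By \eqref{cav} and \eqref{log}, $\bar\chi\le2k\log q$. Thus $\beta_{r+1}\le q^{-1/30}$. It remains to start the induction. We work at level $1$ with $\pi$ in place of $\zeta$. Then $\theta_c=d\rho_c^{k-1}$ and $Z_u=|L_u|$. We use $\s$ itself as the labeling.

Under $\E_0$ the events $c\in L$ are negatively associated, and $\E_0|L|\ge\frac12\sum_c\lambda_c\ge2\ell_0$. So
\begin{equation}\label{chern}
\Pr{}_0(|L|<\ell_0)\le e^{-\E_0|L|/8}.
\end{equation}

{\bf Case 1:} $\ell\ge\sqrt q$. Here \eqref{DV} and \eqref{chern} give $\beta_1\le C\log q/\ell$.

{\bf Case 2:} $\ell<\sqrt q$. Let $s=\sum_c\rho_c$. No edge is monochromatic, so $\KL(P_e\|\bar\nu^{\otimes k})\ge\sum_c\rho_c^k\ge s^k/Q$. By (H4) and \eqref{hyp},
$$\KL(P\|P^\circ)\le1+s\log q-\frac{\theta s^k}k\le1+\log q-\frac\theta k\le\Big(1-\frac\e2\Big)\ell .$$
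Let $a_0=\log(16/\e)$ and $B=\{c:\theta_c\le\theta+a_0\}$. Then $\sum_{c\in B}\lambda_c\ge(1-\e/16)\ell$.

Let $\theta_{a,c}/d$ be the $P^\circ$-probability that an edge blocks $c$, given that the center has value $a$. Relative entropy dominates squared Hellinger distance. So by (H4), the mean over $a$ of $\sum_c(\sqrt{\theta_{a,c}}-\sqrt{\theta_c})^2$ is $O(\log q)$. Thus for a set of $a$ of probability $1-o(1)$, all but $O(\log^5q)$ colors in $B$ have $\theta_{a,c}\le\theta_c+1/\log q$.

For these $a$, the $P^\circ$-mean of $|L\cap B|$ is at least $(1-\e/8)\ell$. By the Chernoff bound, if $\e'=\e'(\e)$ is small then $|L\cap B|\le\e'\ell$ has $P^\circ$-probability at most $e^{-(1-\e/4)\ell}$. The entropy inequality now gives
$$P(|L\cap B|\le\e'\ell)\le\frac{1-\e/2}{1-\e/4}+o(1)\le1-\frac\e5 .$$
Also $\E_P|L\setminus B|\le C\ell$, by \eqref{DV}. Take $\delta\le\e'$. Then the soft vertices contribute at least some constant $\eta_1>0$ to $\sum_{c\in B}\bar\pi(c)$.

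On $B$ we have $\bar\pi(c)=\rho_c\le2/q$. So for at least $\eta_1q/4$ colors in $B$, soft vertices supply at least a fraction $\eta_1/4$ of $\bar\pi(c)$. These colors are $\frac{\eta_1}{28}$-open, and each has $\lambda_c\ge e^{-a_0}\ell/q$. So Lemma \ref{Z} applies.

To bound $\bar\chi$, note that $(u,e)$ contributes only if $u$ is pinned and $e$ is the only edge blocking some color at $u$. Let $U$ count the colors blocked at most once. It is a sum of negatively associated indicators, and $\E_0U\le C\log q\,\E_0|L|$. Put $F=U\1[|L|<\ell_0]/\log^2q$. By Cauchy--Schwarz and \eqref{chern}, $\E_0e^F\le2$. So \eqref{DV} gives $\bar\chi\le C\log^3q$, and $\beta_2\le q^{-1/C}$.
\end{proof}

\subsection{The messages converge}
Let $N_r=\sum_e\sum_{u\in e}\|x^r_{u\to e}-1\|_\infty^m$.

\begin{lemma}\label{ent}
There is $K$ such that every balanced $\s$ has $N_s\le nq^{-M/2}$ for some $s\le K$.
\end{lemma}
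\begin{proof}
If not, there is a sequence of pairs $(H,\s)$ with $n\to\infty$ along which the inequality eventually fails for every fixed $s$. Pass to a subsequence along which the averages below converge for each fixed level $r$. Symbols such as $\Phi$ and $\beta$ denote the $\limsup$ over $r$ of these limits, and the estimates are read in this limit. We show that $\Phi\le2q^{-M}$.

Let $\gamma=1/(200k)$. For soft $u$, call $(u,c)$ {\em light} if $x_u(c)\le q^\gamma$ and {\em heavy} otherwise. Consider the vertex averages $F,J,\Xi,D$ of the following quantities, where the sums are over the edges at $u$ and $X=X_{e\to u}$:
\begin{align*}
F&:\ \tfrac1q\#\{e\text{ hard for }u\},&J&:\ \sum_e\av{X\1[\xi>q^{k\gamma}]},\\
\Xi&:\ \sum_e\av{(X-1/Q)^2\1[X<1]},&D&:\ \frac1d\sum_{e\text{ not hard}}\av{(x_{u\to e}-x_u)^2\1_{\rm light}}.
\end{align*}

{\bf Step 1: error terms.} Let $Y$ be a set of pairs $(u,c)$, with mass $a=\ol{\sum_c\zeta_u(c)\1_Y}$. Lemma \ref{mix}(i) with $j=k-1$, $b=q$, $\eta=1$, together with \eqref{class}, gives
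\begin{equation}\label{up}
\theta\av{T(q\zeta\1_Y,q\zeta,\dots,q\zeta)}\le Ca\log q+C\Phi/q .
\end{equation}
The pairs with $u$ pinned have mass at most $2\beta$. So $F\le C\beta\log q+C\Phi/q$.

The pairs that are not light have mass at most $C\Phi/\log q$. Suppose $\xi_{e\to v}(c)>q^{k\gamma}$. By \eqref{cav}, either $X^-_{e\to u}(c)=1$ for some $u\in e-v$, or $\xi\le C\prod_uq\zeta_u(c)$ and some factor is not light. So $J\le kF+C\Phi\le C\Phi$.

In $\Xi$, the entries with $\xi>q^{k\gamma}$ contribute at most $J/\ell_0$. Among the others, a fraction $O(\Phi)$ involve a pair that is not light or an edge that was hard at the previous level. For the rest, $(\xi-1)^2\le Cq^{2k\gamma}\sum_u(x_{u\to e}-1)^2$. Hence
$$\Xi\le J/\ell_0+CdQ^{-2}q^{3k\gamma}(\Phi+D).$$
If $u$ is soft and $e$ is not hard, then $x_{u\to e}=x_us/\av{x_us}$, where $s=(1-1/Q)/(1-X^-)$. So the summand of $D$ is at most $Cq^{2\gamma}\av{(1+x_u)(X^--1/Q)^2}$. Using \eqref{log} for the heavy colors, we get $D\le Cq^{3\gamma}(\Xi+\Phi)/d$. Combining these bounds,
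$$\Xi=o(\Phi),\qquad D\le q^{-1/2}\Phi .$$

By \eqref{cav}, $\chi_v\le2\sum_{e,u,c}\tilde\pi_u(c)X^-_{e\to u}(c)$. The terms with $QX^-\le q^{k\gamma}$ sum to at most $2k\theta q^{k\gamma}\le q^{1/28}$. The other light terms have average at most $Cq^\gamma J$. By \eqref{log}, the remaining terms have average at most $C\Phi$. So Lemmas \ref{Z} and \ref{soft} give $\beta\le q^{-1/50}\Phi$. In particular, $(\beta+F)\log q=o(\Phi)$.

{\bf Step 2: the entropy of a new message.} Let $v$ be soft at levels $r-1$ and $r+1$, and write $x'_v=x_v^{r+1}$. For all other $v$ put $x'_v=1$. Then $x_v'=g/\av g$, where
$$g=\prod_e\frac{1-X^r_{e\to v}}{1-1/Q}.\qquad\text{Put}\quad G=\frac1{Q-1}\sum_e(\xi^r_{e\to v}-1)\ge-2\theta .$$
We have $\log g\le-G$. On the colors with $g>0$ we also have $\log g\ge-G-C\sum_e(X-1/Q)^2$. Let $s_v$ be the fraction of colors with $g=0$, so that $\bar s\le F$. Apply Jensen's inequality on the other colors, and use $\av g\ge\delta/2$. This gives
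$$\log\av g\ge-\av G-C\sum_e\av{(X-1/Q)^2\1[X<1]}-Cs_v\log q .$$
Since $\av{\phi(x'_v)}=\av{x'_v\log g}-\log\av g$, Step 1 yields
\begin{equation}\label{step2}
\Phi_{r+1}\le q^{-M}-\frac d{Q-1}\Upsilon+o(\Phi),
\end{equation}
where $\Upsilon$ is the mean of $\av{(x'_v-1)\xi^r_{e\to v}}$ over all pairs $v\in e$.

{\bf Step 3: $\theta\Upsilon\ge-o(\Phi)$.} If $x'_v\ne1$ then $e$ is not hard for any $u\in e-v$, so \eqref{cav} applies to every color. As $x'-1\ge-1$, \eqref{up} shows that edges with a pinned $u\in e-v$ contribute at least $-o(\Phi)$. For the other edges, put $x''=x^r\1_{\rm soft}$. Split $x'=l'+b'$ and $x''=l+b$ into their entries at most $q^\gamma$ and above $q^\gamma$, and expand.

Consider $T(f_1,\dots,f_k)$ with $f_1\in\{1,l',b'\}$, the other $f_i\in\{l,b\}$, and at least one heavy factor. Write $\Phi(c)=\Phi_r(c)+\Phi_{r+1}(c)$. We have $\bar b+\ol{b'}\le C\Phi(c)/\log q$, and so $\theta\prod_i\bar f_i\le C\Phi(c)$ by \eqref{class}. All the factors are at most $q/\ell_0$. Lemma \ref{mix}(i) with $\eta=\ell_0^{-1/2}$ gives
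$$\theta\Big|T-\prod_i\bar f_i\Big|\le C\Big(\eta+\frac1{\eta\ell_0^{k-1}}\Big)\Phi(c)=o(\Phi(c)).$$
In these terms, replacing $x_{u\to e}$ by $x_u$ changes each summand by a factor $1+O(1/\ell_0)$, and so costs $o(\Phi)$.

In the remaining term $(l'-1)\prod l$, the same replacement costs at most $C\theta q^{2k\gamma}\sqrt{\Phi D}=o(\Phi)$. By Lemma \ref{mix}(ii), replacing $T$ by the product of the means costs at most $C\theta q^{2k\gamma}d^{-1/6}\Phi=o(\Phi)$. Thus
$$\theta\Upsilon\ge\theta\av{(\ol{x'}-1)(\ol{x''})^{k-1}}-o(\Phi).$$
By balance, both means differ from $y=q\rho$ by $O(\beta)$ on average over colors. By \eqref{class}, we may replace them by $y$ at a cost $O(\beta\log q)$. Finally, $\av{(y-1)y^{k-1}}\ge\av{y-1}\ge-\beta$. This completes Step 3.

Now \eqref{step2} gives $\Phi\le2q^{-M}$. The bounds on $D$ and $\beta$ then give $N_r/n\le q^{3km}\Phi<q^{-M/2}$ for large $r$, a contradiction.
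\end{proof}

\begin{lemma}\label{con}
There is $K$ such that for balanced $\s$ and $K\le s\le r\le R$,
$$N_r\le K\big(q^{-(r-s)/5}N_s+n^{-2}\big).$$
\end{lemma}
\begin{proof}
We prove the inequality whenever $N_s\le nq^{-M/2}$. By Lemma \ref{ent} and the inequality itself, this covers all sufficiently large $s$. In this proof $\|\cdot\|$ is the $m$-norm on $\mathbb R^q$.

We define sets $W_r$ of {\em wild} vertices. Let $W_s$ consist of the $u$ with some $\|x^s_{u\to e}-1\|_\infty\ge1$. Given $W_r$, call $e\ni v$ {\em tame} for $v$ if $e-v$ misses $W_r$. Let $n_1(v)$ count the other edges at $v$. Put
$$\Lambda_v=\frac1{Q-1}\sum_{e\text{ tame}}(\xi^r_{e\to v}-1),\qquad\omega^{r+1}_v=\max_{e\text{ tame}}\|\xi^r_{e\to v}-1\|_\infty .$$
Let $v\in W_{r+1}$ if $\|\Lambda_v\|>1/10$ or $n_1(v)>\sqrt q$. By induction, a vertex that is not wild sends only soft messages with $x\le2$, and so $\omega\le2^k$.

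For $v\notin W_{r+1}$, let $1+a_v^{r+1}$ be the vector $x_v$ computed from the tame edges alone. For wild $v$ let $a_v^{r+1}=0$. Off $W_{r+1}$ we have
\begin{equation}\label{a}
a_v^{r+1}=-\Lambda_v+\av{\Lambda_v}+O\big(\Lambda_v^2+\av{\Lambda_v^2}+\omega_v^{r+1}Q^{-1}\log q\big).
\end{equation}
Let $\iota_{u,e}$ indicate that $e'-u$ meets $W_{r-1}$ for some edge $e'\ne e$ at $u$. For $r>s$ and $u\notin W_r$,
$$x^r_{u\to e}=1+a_u^r+O(\omega_u^r/Q+\iota_{u,e}).$$
So, with $n_2(v)=\sum_{e\ni v}\sum_{u\in e-v}\iota_{u,e}$, for each color we have
\begin{equation}\label{Lam}
\Lambda=\frac{Aa^r}{Q-1}+O\Big(\frac{A((a^r)^2+\omega^r/Q)+n_1+n_2}Q\Big).
\end{equation}
Define
$$\Psi_r=\sum_v\|a^r_v\|^m+|W_r|+q^{-1/4}|W_{r-1}|+Q^{-m/2}\sum_v(\omega_v^r)^m,\qquad\psi=(\Psi_r/n)^{1/m}.$$
The formulas above give $\Psi_{s+1}\le q^{3km}N_s$, $N_r\le q^{3km}\Psi_r$ and $\sum_v(\omega_v^{r+1})^m\le q^{3k}\Psi_r$. It therefore suffices to prove that
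\begin{equation}\label{Psi}
\Psi_{r+1}\le q^{-1/5}\Psi_r+n^{-2}\qquad\text{whenever }\Psi_r\le nq^{-M/3}.
\end{equation}
As $M$ is large, $\psi\le q^{-10}$, and (H3) applies to all the sets below.

{\em The mean of $a^r$.} Call a quantity {\em small} if it is $O(q^{-1/3}\psi+qn^{-1/10})$. By \eqref{Lam}, $\ol{|\Lambda(c)|^m}\le(q\psi)^m$. So $\ol{\Lambda^2}$ is small. The vertices that are wild at one of the levels $r-1,r,r+1$, or within distance two of such a vertex, have density at most $(q^2\psi)^m$. Their contribution to each mean below is small. Averaging \eqref{a} and \eqref{Lam}, and using $\av{a^r}=0$, shows that $\ol{a^{r+1}}+\frac{(k-1)d}{Q-1}\ol{a^r}$ is small. By balance, $\ol{a^r}$ and $\ol{a^{r+1}}$ both differ from $q\rho-1$ by a small quantity. Hence $\ol{a^r}$ is small.

{\em The terms containing $A$.} Interpolating between (H1) and $\|A'\|_{\infty\to\infty}\le2kd$ gives $\|A'/Q\|^m_{m\to m}\le C\theta^m/d$. Apply this to each color, and treat the means of $a^r$, $(a^r)^2$ and $\omega^r/Q$ separately. These means are small. So the terms of \eqref{Lam} that contain $A$ contribute at most $q^{-1/2}\Psi_r+n^{-3}$ to $\sum_v\|\Lambda_v\|^m$.

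{\em The terms $n_1,n_2$.} Let $Y=\{v:n_2(v)>\sqrt q\}$. A vertex $u$ counted in $n_2(v)$, for $v\in Y$, lies in two edges that meet $Y\cup W_{r-1}$. By (H3), these vertices together with $Y\cup W_{r-1}$ form a set $U$ of size at most $3(|Y|+|W_{r-1}|)$. Each edge $e$ that is counted has two vertices in $U$. By (H3) again, $\sqrt q\,|Y|\le2k^2|U|$. Hence $|Y|\le C|W_{r-1}|/\sqrt q$. Also $n_2$ is nonzero on at most $(kd)^2|W_{r-1}|$ vertices. As $m$ is large,
$$\sum_v\min\{1,q(Cn_2(v)/Q)^m\}\le C|W_{r-1}|/\sqrt q .$$
In the same way $n_1>\sqrt q$ on at most $C|W_r|/\sqrt q$ vertices, and the last bound holds for $n_1$ with $W_r$ in place of $W_{r-1}$.

Altogether, $\sum_v\min(1,\|\Lambda_v\|^m)\le Cq^{-1/4}\Psi_r+Cn^{-3}$. Now \eqref{a} and the definition of $W_{r+1}$ give \eqref{Psi}.
\end{proof}

\subsection{From most vertices to all vertices}
Lemma \ref{con} alone gives only $N_R\le n^{1-1/C}$. To go further, we bound messages of a low level in terms of messages of a higher level.

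\begin{lemma}\label{tree}
Let $r<r'\le R$, and suppose that the $r'$-ball of $u\in e$ has no cycle. Fix a cell of $\cT_{r'}(u,e)$. Let $\tau$ be the largest value of $\|x-1\|_\infty$ among its messages at depth at most $r$. Then
$$\mu\big(\|x^r_{u\to e}-1\|_\infty^m\mid\text{\rm the cell}\big)\le K(q^{-mr/3}+\tau^m).$$
\end{lemma}
\begin{proof}
We may assume that $r$ is large and that $\tau\le\tau_0$, for a constant $\tau_0(q)\le q^{-5}$. In particular all vertices at depth at most $r$ are free. For $w$ at depth $r-j$, let $\nu_w$ be the cell measure of its subtree. Let $x^j_w$ be the level $j$ message from $w$ towards the root, which is a random variable under $\nu_w$. Cells of height $j$ refine the given cell. So the mean of $x_w^j$ is $q$ times the marginal of $w$, and this is $1+O(\tau)$. Let $\e_j^m$ be the maximum over such $w$ of $\nu_w(\|x_w^j-1\|_\infty^m)$.

Suppose that $\e_j\le q^{-3}$, and let $w$ be at depth $r-j-1$. Under $\nu_w$, the subtrees of the children of $w$ have density at most $q$ with respect to the product of their own measures. Under this product, $g(c)=\prod_{e'}(1-\frac{\xi_{e'}(c)-1}{Q-1})$ has independent factors. Each has mean $1+O(\tau/Q)$ and is within $C\e_j/Q$ of $1$ in $L^m$. Applying Burkholder's inequality inductively to the normalized partial products gives
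$$\|g(c)-1\|_{L^m}\le C\sqrt d\,\e_j/Q+C\theta\tau .$$
If $x_w^{j+1}$ is soft, then $\|x_w^{j+1}-1\|_\infty\le C\|g-1\|_\infty$. If it is pinned, then at least two children have $\|x^j-1\|_\infty>1/\log^2q$. Hence
$$\e_{j+1}^m\le q^2\big(C\sqrt d\,\e_j/Q+C\theta\tau\big)^m+q^{m+1}(kd)^2(\e_j\log^2q)^{2m},$$
and so $\e_{j+1}\le q^{-1/3}\e_j+q\tau$. The edge $e$ forbids at most one color at $u$, so $\mu(\cdot\mid\text{the cell})\le2\nu_u$. It therefore remains to find a constant $r_1$ with $\e_{r_1}\le q^{-3}$.

By Lemma \ref{con} and Lemma \ref{bal} with $h=1$, we have $\mu(N_j)/n\le Kq^{-j/5}+o_n(1)$ for each fixed $j$. Choose $r_1$ with $\mu(N_{r_1})\le q^{-4m}n$. Let $\e_*$ be the mean of $\|x^{r_1}-1\|_\infty^m$ for a uniform proper coloring of the tree of height $r_1$. By symmetry, this mean is unchanged if one color is forbidden at the root.

In any cell whose messages down to depth $r_1$ are within $\tau_0$ of $1$, the law of the values down to depth $r_1$ is within $K\tau_0$ of this uniform law. For a sufficiently large constant height, the cell of a random pair $(u,e)$ under $\mu$ has this property with probability at least $1/2$. So $\e_*\le2q^{-4m}+K\tau_0$. Then $\e_{r_1}^m\le\e_*+K\tau_0\le q^{-3m}$, provided that $\tau_0$ is small.
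\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
By Lemma \ref{props}, it is enough to deduce thawing from (H1)--(H4). Let $\|h\|^2+\cE(h)=1$, and put
$$h_1=h\cdot\min\{1,(2-2n^{1/10}\Delta)_+\}.$$
Then $h_1$ is supported on balanced configurations, and $\|h-h_1\|^2\le n^{-1/10}$ by Lemma \ref{bal}. A move changes $\Delta$ by at most $n^{-0.99}$, and so $\cE(h_1)\le3$.

Let $R_1=\lceil\frac6m\log_qn\rceil$ and $R_2=(5k+3)R_1$. Suppose that the $R_2$-ball of $u\in e$ has no cycle. Let $\Pi$ be conditional expectation under $\mu$ given the cell of $\cT_{R_2}(u,e)$, and let $\varphi=\|x^{R_1}_{u\to e}-1\|^m_\infty\le q^m$. Then
$$\mu(\varphi h_1^2)\le2\mu\big(\varphi(\Pi h_1)^2\big)+2q^m\|h_1-\Pi h_1\|^2\le2\mu\big((\Pi\varphi)h_1^2\big)+2q^m\|h_1-\Pi h_1\|^2 .$$
Sum this over $(u,e)$. Use Lemma \ref{tree} for $\Pi\varphi$, Lemma \ref{cell} for the last term, and (H2) for the balls with cycles. Since $nq^{-mR_1/3}\le1/n$, we obtain
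$$\mu(N_{R_1}h_1^2)\le(kd)^{3R_2}+K(kd)^{R_1}\sum_{i=0}^{R_1}\mu(N_{R_2-i}h_1^2).$$
We have $kd\le q^k$. So by Lemma \ref{con}, the last term is at most $Kq^{-R_1/5}\mu(N_{R_1}h_1^2)+1$. It follows that $\mu(N_{R_1}h_1^2)\le2q^{3kR_2}$. One more use of Lemma \ref{con} gives
$$\sum_{R/2\le r\le R}\mu(N_rh_1^2)\le Kq^{3kR_2-(R/2-R_1)/5}+KRn^{-2}=o_n(1),$$
because $m$ is large in terms of $k$. Outside $\cG$, the sum of these $N_r$ is at least $q^{-m}$. So $\|\1_{\cG^c}h\|^2=o_n(1)$, uniformly in $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Suppose first that $d<q/(4k)$. Then $|L_u|\ge q-d$, and Lemma \ref{boch}, which holds for every $d$, gives
$$\|\cL f\|^2\ge\Big(\frac{q-d}2-(k-1)d\Big)S\ge\frac q4\,\cE(f).$$
For larger $d$ we apply Lemma \ref{main} and Theorem \ref{det}. In either case, w.h.p.\ $\mu$ has gap at least $\ell/C$ for all sufficiently small $t$.

W.h.p.\ $\Omega_q\ne\emptyset$. This is clear if $d<q$. For large $d$, the chromatic number of $H_{n,d;k}$ is w.h.p.\ $(1+o(1))\big(\frac{(k-1)d}{k\log d}\big)^{1/(k-1)}$, by Frieze and \L uczak \cite{FL} and Bennett and Frieze \cite{BF}. This is less than $q$ when $q\le d\le Q\log q$.

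Extend any $f:\Omega_q\to\mathbb R$ by zero, and let $t\to0$. Then $\mu$ tends to the uniform measure on $\Omega_q$, and $\cE(f)$ tends to the normalized Laplacian form of $\G_q$. So the inequality $\cE(f)\ge\ell\Var(f)/C$ holds on $\G_q$. This proves (i).

Glauber Dynamics crosses each edge of $\G_q$ with probability at least $1/(qn)$. It is an average of projections, and so has no negative eigenvalues. Its relaxation time is therefore at most $Cqn/\ell$. Since $|\Omega_q|\le q^n$, the bound on the mixing time follows. This proves (ii).
\end{proof}

\end{document}
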